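# The Landau–Ginzburg/Calabi–Yau correspondence for the quintic threefold in all genera

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Chiodo–Ruan conjecture: in every genus, the Gromov–Witten theory of the quintic threefold and the FJRW theory of the Fermat quintic singularity agree after analytic continuation and quantization of the genus-zero symplectic transformation. In a common frame, the two theories are the expansions at $q=0$ and $q=\infty$ of the same rational functions.

## 1. Introduction

Quantum singularity (FJRW) theory was constructed in [FJR, PV, CLL, KL]. As Kiem and Li explain, a main purpose is Witten's proposal [Wi] that curve counting on a Calabi–Yau hypersurface can be computed from the Landau–Ginzburg model of its equation. For the quintic $Q=\{\sum x_i^5=0\}\subset\mathbb P^4$, Chiodo and Ruan [CR] made this a precise conjecture in all genera. The best previous results are the following.

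- Genus zero is due to Chiodo–Ruan [CR], and genus one to Guo–Ross [GR].
- All-genus correspondences are known for elliptic orbifold lines [KS, MR], for quotients of Fermat hypersurfaces by the maximal group [IMRS], and for the cubic curve [LSZ].
- For the quintic, Chang–Guo–Li [CGL] proved finite generation and the BCOV Feynman rule. Chang–Guo–You–Zhang [CGYZ] proved the conifold gap and finite generation on both sides. These results treat each side separately and do not identify the two holomorphic ambiguities.
- Guo, Janda and Ruan announced work in progress on the conjecture in 2020. I know of no written proof for any $g\ge2$.

This paper proves the conjecture for all $g$.

### 1.1 Graph sums

Let $V$ carry a nondegenerate symmetric pairing. We write $*$ for adjoints and identify bivectors with endomorphisms. An *isometry* is an invertible $R(z)$ with $R^*(-z)R(z)=1$. The symbol $[\ ]_+$ discards negative powers of $z$.

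Let $F=(F_{g,n})$, for $2g-2+n>0$ and $n\geq 1$, be symmetric multilinear forms on $V[[z]]$, each vanishing on high powers of $z$. Let $R:V[[z]]\to V'[[z]]$ be an isometry and put $M=R^{-1}$. Define $(R\cdot F)_{g,n}(a_1,\dots,a_n)$ as the sum over connected stable graphs of type $(g,n)$, weighted by $1/|\mathrm{Aut}|$, with $F$ at the vertices, $Ma_i$ on the legs, and
$$\frac{1-M(z)M^*(z')}{z+z'}$$
on the edges. This is Givental's quantization of $R$. It satisfies $(R'R)\cdot F=R'\cdot(R\cdot F)$ [Gi2, PPZ].

### 1.2 The two theories

The sign $+$ refers to Gromov–Witten (GW) theory and $-$ to FJRW theory.

- $V_+$ has basis $\mathbf 1_+,H,H^2,H^3$ and pairing $(a,b)_+=\int_Qab$.
- $V_-$ has basis $\phi_0=\mathbf 1_-,\phi_1,\phi_2,\phi_3$ and pairing $(\phi_i,\phi_j)_-=\frac15\delta_{i+j,3}$.

The class $\phi_{m-1}$ denotes a marking where the spin bundle has monodromy $e^{2\pi im/5}$. FJRW invariants are integrals of Witten's class, with the sign of [FJR], over the moduli of 5-spin curves. Other normalizations multiply the pairing by $\lambda$ and the genus-$g$ invariants by $\lambda^{1-g}$; [GR] uses $\lambda=25$.

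An insertion $a(z)$ means $a(\psi)$. Put $\deg H^i=\deg\phi_i=i$ and $\deg z=1$. In both theories an $n$-point invariant vanishes unless its insertions have total degree $n$. Given a background $\mathbf t$, set
$$\langle\!\langle a_1,\dots,a_n\rangle\!\rangle_g=\sum_m\frac1{m!}\langle a_1,\dots,a_n,\mathbf t^{\otimes m}\rangle_g,\qquad (a,S(z)b)=(a,b)+\Big\langle\!\Big\langle a,\frac b{z-\psi}\Big\rangle\!\Big\rangle_0. \tag{1}$$

For $k>0$ prime to 5, let $\bar k\in\{1,2,3,4\}$ be its residue. Products over $b$ run over $b\equiv k/5 \bmod 1$. Define
$$A_d(h,z)=\frac{\prod_{j=1}^{5d}(5h+jz)}{\prod_{j=1}^d(h+jz)^5},\qquad \alpha_k(z)=\frac{\prod_{0<b<k/5}(bz)^5}{(k-1)!\,z^{k-1}},$$
$$I^+=\sum_{d\ge0}q^{H/z+d}A_d(H,z),\qquad I^-=\sum_kq^{-k/5}\alpha_k(z)\phi_{\bar k-1}.$$
With $\theta=q\partial_q$, both solve the Picard–Fuchs equation $\theta^4I=5q\prod_{m=1}^4(5\theta+m)I$.

Write $I^\pm=X^\pm(\mathbf 1_\pm+\tau^\pm/z+\cdots)$. Let $S^\pm$ be the operator (1) at background $\tau^\pm$, with Novikov variable 1. We use two genus-zero results.

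- The mirror theorems [Gi1, LLY, CR] state that $I^\pm=X^\pm S^{\pm*}\mathbf 1_\pm$.
- After continuation from $q=0$ to $q=\infty$, one has $I^+(-z)=\mathbb U(z)I^-(-z)$ for an isometry $\mathbb U$ independent of $q$ [CR].

The normalized ancestor correlators, at background $\tau^\pm$, are
$$\mathcal A^\pm_{g,n}(a_1,\dots,a_n)=(X^\pm)^{2-2g-n}\big\langle\!\big\langle[(S^\pm)^{-1}a_1]_+,\dots,[(S^\pm)^{-1}a_n]_+\big\rangle\!\big\rangle_g .$$

### 1.3 Results

Put $D=z\theta$, $\xi=5^5q$ and $\mathcal O=\mathbb C[q^{\pm1},(1-\xi)^{-1}]$. Let $\mathsf B$ have as basis the operators
$$b_0=1,\quad b_1=D,\quad b_2=(1-\xi)D^2,\quad b_3=D\circ b_2-\tfrac25\xi z^2D,$$
with $\deg b_i=i$ and $(b_i,b_j)=5\delta_{i+j,3}$. Define
$$\mathbf I^\pm(b_i)=b_iI^\pm,\qquad G^\pm=(S^{\pm*})^{-1}\mathbf I^\pm .$$
The quantum differential equation shows that $G^\pm$ is polynomial in $z$, and it preserves degree.

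It is also an isometry. The Picard–Fuchs equation reads $Db_3I=\frac{24}{625}\xi z^4I$. So $D$ acts on the $b_i$ by a matrix $\mathsf m$ that is self-adjoint, even in $z$, and nilpotent at $q=0$. The series $Y=\mathbf I^{+*}(-z)\mathbf I^+(z)=1+O(q)$ satisfies $DY=[Y,\mathsf m]$, which forces $Y=1$. The claim for $G^-$ follows because $\mathbb U$ is an isometry.

**Theorem 1.** *Let $2g-2+n>0$ and $a_1,\dots,a_n\in\mathsf B[z]$. There is one rational function $f\in\mathcal O$ whose expansions at $q=0$ and $q=\infty$ are, respectively,*
$$(G^{+*}\cdot\mathcal A^+)_{g,n}(a_1,\dots,a_n)\quad\text{and}\quad(G^{-*}\cdot\mathcal A^-)_{g,n}(a_1,\dots,a_n).$$

**Theorem 2 (LG/CY correspondence).** *All $\mathcal A^\pm_{g,n}$ converge and continue meromorphically along every path in $\mathbb C\setminus\{0,5^{-5}\}$. After continuation along the path defining $\mathbb U$,*
$$\mathcal A^+=R_{\mathbb U}\cdot\mathcal A^-,\qquad R_{\mathbb U}=S^+\,\mathbb U\,(S^-)^{-1}. \tag{2}$$

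The descendant potential $\mathcal D$ is $\widehat S^{-1}$ applied to the ancestor potential, up to a scalar. So (2) is the Chiodo–Ruan conjecture $\mathcal D^{GW}\propto\widehat{\mathbb U}\mathcal D^{FJRW}$, written in ancestor form. Both theorems include $n=0$, that is, the potentials $F_g$ for $g\geq2$. In particular, the GW and FJRW invariants of genus at most $g$ determine each other. Section 8 extends (2) to classes on $\overline M_{g,n}$ and to the broad sector.

### 1.4 Method

We use the Mixed-Spin-P (MSP) fields of Chang–Li–Li–Liu, keeping both degree variables $x,y$. Localization places GW theory at one root of
$$yq+x/q=1$$
and FJRW theory at the other. MSP invariants are Laurent polynomials in $x$ and $y^{1/5}$, so they are unchanged when the roots are exchanged. This symmetry gives the correspondence.

Resumming localization graphs into an $R$-matrix goes back to Givental [Gi2]; see also [CGT] and, for MSP fields, [CGL]. Sections 4 and 5 follow the pattern of Brown [Br]. I was also guided by Iritani's Fourier analysis of master spaces [Ir]. As far as I recall, exchanging the fixed components of a master space by monodromy has also appeared in work on Virasoro constraints for projective bundles; no such result is used here.

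## 2. MSP localization

### 2.1 The invariants

An MSP field is a pointed twisted curve with line bundles $L,N$ and sections
$$\varphi\in H^0(L)^{\oplus5},\quad\rho\in H^0(L^{-5}\otimes\omega^{\log}),\quad\mu\in H^0(L\otimes N),\quad\nu\in H^0(N).$$
The pairs $(\varphi,\mu)$, $(\rho,\nu)$ and $(\mu,\nu)$ must be nowhere zero. Put $d_0=\deg L\otimes N$ and $d_\infty=\deg N$. We allow scheme markings at which $\rho$ vanishes, and orbifold markings where $L$ has monodromy $e^{2\pi im/5}$ with $1\le m\le4$. The group $\mathbb C^*$ scales $\mu$, with equivariant parameter $t$.

By [CLLL1], the moduli of stable MSP fields has an equivariant virtual class with proper support, of dimension
$$d_0+d_\infty+1-g+n-\tfrac45\textstyle\sum m_i. \tag{3}$$

We set $t=-1$ after integration. At a scheme marking we insert polynomials of degree at most 4 in $h=c_1(L)$. The map $h\mapsto(H,1)$ identifies these with $V_+\oplus V_1$, where $V_1=\mathbb C\mathbf 1_1$. The insertion $\phi_{m-1}$ means $(-1)^m$ times an orbifold marking of type $m$. For insertions in $V[z]$, where $V=V_+\oplus V_1\oplus V_-$, define
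$$\langle a_1,\dots,a_n\rangle^M_g=\sum_{d_0,d_\infty}x^{d_0}(-s)^{5d_\infty}\int\prod_ia_i(\psi_i),\qquad y=s^5 .$$

### 2.2 The localization formula

Fixed loci are indexed by graphs [CLLL2]. Vertices lie at level 0 ($\mu=0$), level 1 ($\varphi=\rho=0$) or level $\infty$ ($\nu=0$). A vertex is *stable* if it is a curve rather than a point. Edges have type $01$, $1\infty$ or $0\infty$. A $01$-edge and a $1\infty$-edge meeting with opposite tangent weights count as one $0\infty$-edge.

A stable level-$\infty$ vertex has $d_\infty=-(2g_v-2+n_v)/5$, and each adjacent edge has $d_\infty\ge1/5$. So $d_\infty\ge-(2g+n)/5$, and clearly $d_0\ge0$. An equivariant integral over a proper class vanishes when (3) exceeds the degree of the integrand. Hence
$$\langle a_1,\dots,a_n\rangle_g^M\in\mathbb C[x,s^{\pm1}]. \tag{4}$$

Call a node at the level-$\infty$ end of an edge *broad* if $L$ has trivial monodromy there. Every $0\infty$-edge ends in a broad node. For graphs without broad nodes, the localization formula of [CLLL2, §§3–4] is the following in our normalization.

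**Stable vertices.** Let $c_\pm$ be the multiplicative classes with $c_\pm(u)=1/(1\mp u)$.

- Level 0 gives GW invariants of $Q$, twisted by $c_+(R\pi_*L)$, with Novikov variable $x$.
- Level 1 gives Hodge integrals. In genus zero the integral is $-5\int_{\overline M_{0,n}}$.
- Level $\infty$ gives $(-1)^{g-1}s^{2-2g-n}$ times FJRW invariants twisted by $c_-(R\pi_*L^{-1})$.

The signs come from two comparisons. The class of maps with $p$-fields is $(-1)^{d+1-g}$ times the GW class [CL1, CJW]. The cosection-localized spin class is $(-1)^{g-1+\sum(m_i-1)}$ times the FJRW class [CLL].

**Nodes.** A node with tangent weights $w,w'$ on the coarse curve contributes $\eta^{-1}/(w+w')$. The weight on a stable vertex is $-\psi$. The pairing $\eta$ is the orthogonal sum of
$$\eta|_{V_+}(a,b)=\int_Q\frac{ab}{1-H},\qquad\eta(\mathbf 1_1,\mathbf 1_1)=-5,\qquad\eta|_{V_-}=-(\ ,\ )_- .$$

**Edges.** An oriented edge $e$ has tangent weight $w_e$ at its start and $-w_e$ at its end. It contributes a bilinear form $\eta(a,B_eb)$. Reversing the edge replaces $B_e$ by $B_e^*$.

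A $01$-edge of degree $(k,0)$ has weight $w=(H-1)/k$ at level 0, and
$$\eta(a,B_e\mathbf 1_1)=-\frac{x^k}k\int_Q\frac{a\,A_k(H,-w)}{k!\,(-w)^k}. \tag{5}$$
Its moving deformations have weights $H-jw$ (five times each) and $jw$, for $1\le j\le k$. Its moving obstructions have weights $jw-5H$, for $1\le j\le5k$. The fixed obstruction gives $-[Q]$. Any other function of $w_e$ is understood to be placed under this integral.

A $1\infty$-edge of degree $(0,k/5)$, with $5\nmid k$, has weight $w=-5/k$ at level 1. With $l=\lfloor k/5\rfloor$, its only nonzero entry is
$$\eta(\mathbf 1_1,B_e\phi_{4-\bar k})=-\frac{s^k}k\,\frac{\alpha_k(w)}{l!\,(-w)^l}. \tag{6}$$
Its moving deformations have weights $-jw$ for $1\le j\le l$, and $jw$ for $1\le j<k$. Its obstructions have weights $-bw$ (five times each) for $0<b<k/5$. Both kinds of edge have $k$ automorphisms.

No two of these tangent weights at the same level sum to zero modulo $H$.

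**Ends.** A leg $a(\psi)$ at an edge end of weight $w$ inserts $a(-w)$. An unmarked end inserts $-\delta(-w)$, where
$$\delta(z)=z\mathbf 1_++z\mathbf 1_1+\frac{sz}{1-z/5}\phi_0 .$$
At level $\infty$, an unmarked end lies on an edge of integral degree $j$. We count that edge as (6) with $k=5j-1$. Its one extra deformation of $\nu$ gives the denominator in $\delta$.

There is one exception. The $1\infty$-edge with $k=1$ and an unmarked level-1 end is unstable, so it does not occur.

**String equation.** The vertex theories satisfy the string equation with $\delta(z)/z$ in place of the unit. This is standard at levels 0 and 1. At level $\infty$, adding a $\phi_0$-marking subtracts from $R\pi_*L^{-1}$ a line bundle with first Chern class $-\psi/5$. The integrand therefore gains the factor $(1-\psi/5)/s$, which $\delta(\psi)/\psi$ cancels.

### 2.3 Broad nodes

A *pure loop* is a graph with no legs and no stable vertices, in which every vertex has two edges. Chang and Li [CL2, Theorem 1.2] state that an irregular graph that is not a pure loop contributes zero. Every graph with a broad node is irregular. We use only part of this statement.

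Call a cycle of $0\infty$-edges a *necklace* if:

- its vertices have genus 0;
- its level-0 vertices have degree 0 and meet no further $0\infty$-edge;
- all further special points on its level-$\infty$ vertices have type $\phi_0$.

What we use is that **a graph contributes zero if it has a broad node that is not on a necklace.** We do not assume that necklaces with attachments vanish, because their classes are built from those of pure loops. Our argument works whether or not they contribute.

Edges attach to a necklace at nodes of the kinds in §2.2: either $\rho$ vanishes there, or the node is an orbifold point. The normalization sequence therefore splits them off with the same factors. We regard a necklace as an additional genus-one vertex with inputs in $(V_+\oplus V_-)[[z]]$.

**Lemma 3.** *A necklace with $n\ge1$ inputs vanishes if their total degree is at least $n$. The sum of the necklaces with a given underlying cycle satisfies the string equation at level 0 and at level $\infty$, up to adding a constant multiple of that sum.*

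*Proof.* Let $v$ be a stable vertex with loop nodes $p,p'$ and $n_v$ inputs. At level 0, the bundles $L$ and $N$ are trivial on its curve, and $\rho$ is a section of $\omega(p+p')$. At level $\infty$, the bundles of $\rho$ and $\mu$ are trivial. There the pushforward of $L$ to the coarse curve has degree 0 on the components between $p$ and $p'$, and degree $-1$ on the others.

In each case the bundles of weight zero have $H^1=0$, and their $H^0$ maps isomorphically to the fibres at $p$ and $p'$. So shrinking $v$ to a node changes neither the fixed fields, nor their obstruction theory, nor the cosection. The virtual class is therefore the product of the class of a pure loop with $\prod_v[\overline M_{0,n_v+2}]$.

A pure loop has virtual dimension zero. Indeed, each edge contributes 5, from eight fields minus two scalings and one rotation, and each node imposes five conditions. So the necklace has dimension $\sum_v(n_v-1)<n$, where the sum is over stable vertices. This proves the first claim.

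The string equation on $\overline M_{0,n_v+2}$ also lowers the powers of $\psi$ in the loop factors $1/(w-\psi)$ and $1/(w'-\psi')$. This multiplies the contribution by $1/w+1/w'$. At an unstable vertex, adding a marking replaces $1/(w+w')$ by $1/(ww')$, which is the same factor. The weights act as constants because the loop class has dimension zero. ∎

## 3. Resummation

From now on, $\langle\!\langle\ \rangle\!\rangle$ and $S$ refer to the sum of the vertex theories, including necklaces, with pairing $\eta$. Let $\mathfrak m=(x,s)\subset\mathbb C[[x,s]]$. A background $\mathbf t$ is *small* if $\mathbf t_+$, $\mathbf t_1$ and $\mathbf t_-/s$ have coefficients in $\mathfrak m$.

### 3.1 The vertex theories in genus zero

For small $\mathbf t$, and $\eta$-dual bases $e_i,e^i$, the points
$$\mathbf f(z)=\mathbf t(z)-\delta(z)+\sum_i\Big\langle\!\Big\langle\frac{e_i}{-z-\psi}\Big\rangle\!\Big\rangle_0e^i \tag{7}$$
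form a product $\mathcal L_+\times\mathcal L_1\times\mathcal L_-$. The factor $\mathcal L_1$ is Givental's cone of a point. It consists of the series $-ze^{-u/z}(1+\epsilon(z))$, where $u\in\mathfrak m$ and $\epsilon\in\mathfrak m[[z]]$.

Write $\log c_\pm(u)=\sum_{k\ge1}\sigma_k^\pm u^k/k!$. Using Bernoulli polynomials, put
$$\ell_\pm(u,z)=\sum_{k\ge1}\sigma^\pm_k\frac{\mathrm B_{k+1}(u/z)z^k}{(k+1)!}.$$
Then
$$\ell_\pm(u+z,z)-\ell_\pm(u,z)=\log c_\pm(u),\qquad\ell_\pm(u,-z)=-\ell_\pm(u+z,z). \tag{8}$$
Let $\Delta_+=\exp\ell_+(H,z)$, and let $\Delta_-$ multiply $\phi_{m-1}$ by $\exp\ell_-((1-m/5)z,z)$. Quantum Riemann–Roch gives
$$\mathcal L_+=\Delta_+\mathcal L^{GW},\qquad\mathcal L_-=s\,\Delta_-\mathcal L^{FJRW}. \tag{9}$$

The first identity is [CG]. The second follows from Chiodo's formula [Ch],
$$(k+1)!\,\mathrm{ch}_k(R\pi_*L^{-1})=\mathrm B_{k+1}(-\tfrac15)\kappa_k-\sum_i\mathrm B_{k+1}(1-\tfrac{m_i}5)\psi_i^k+\text{boundary terms}.$$
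As in [CZ] and [CR, §4], the $\psi$ and boundary terms give the quantization of $\Delta_-$. The $\kappa$ terms then put the dilaton shift at
$$z\exp\big(\ell_-(4z/5,z)-\ell_-(-z/5,z)\big)\phi_0=\frac{z\phi_0}{1-z/5},$$
in agreement with $\delta$.

By (9), these cones have the usual properties [Gi3]. The tangent space at $\mathbf f$ is $T=S^{-1}V[[z]]$, and $\mathbf f\in zT$. For a family of points and a derivation $\partial$ in its parameters, $z\partial$ preserves $T$. The operator $S$ is an isometry, $S\equiv1\bmod\mathfrak m$, and
$$\frac{\eta(a,b)}{w+w'}+\Big\langle\!\Big\langle\frac a{w-\psi},\frac b{w'-\psi}\Big\rangle\!\Big\rangle_0=\frac{\eta(S(w)a,S(w')b)}{w+w'}. \tag{10}$$

### 3.2 Tails and chains

Fix $\mathbf t(z)$ to be the sum of all *tails*, meaning genus-zero trees without legs attached to a vertex by one edge. It is small, by induction on the size of the tree.

Beyond the first edge $e$ of a tail there is another edge, an unmarked end, or a stable vertex. These are the three terms of (7) at $z=w_e$. So $\mathbf t$ equals $\sum_eB_e\mathbf f(w_e)/(w_e-z)$, except that the unstable term $-25s\phi_0/(5-z)$ is omitted. Since $-\delta_-=5s\phi_0-25s\phi_0/(5-z)$, we obtain
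$$\mathbf t(z)-\delta(z)=-z(\mathbf 1_++\mathbf 1_1)+5s\phi_0+\sum_e\frac{B_e\mathbf f(w_e)}{w_e-z}. \tag{11}$$
Equations (7) and (11) have a unique small solution. Indeed, (7) does not lower the $\mathfrak m$-adic order of a difference of solutions, and $B_e$ raises it.

Define
$$\eta(a,\mathbb S(z)b)=\eta(a,b)+\Big\langle a,\frac b{z-\psi}\Big\rangle^M_0,$$
$$F_{g,n}(a_1,\dots)=\langle\!\langle[S^{-1}a_1]_+,\dots\rangle\!\rangle_g,\qquad F^M_{g,n}(a_1,\dots)=\langle[\mathbb S^{-1}a_1]_+,\dots\rangle_g^M .$$
Here $\mathbb S$ is expanded at $z=\infty$. By (4), $F^M$ takes values in $\mathbb C[x,s^{\pm1}]$ on $V[z]$.

Say that $\mathbf g\in V\otimes\mathbb C(z)[[x,s]]$ satisfies the *residue condition* if
$$\mathbf g(z)-\sum_e\frac{B_e\,\mathbf g(-w_e)}{z+w_e}\quad\text{has no poles in }\mathbb C^*. \tag{12}$$
Only the component of $\mathbf g$ at the end of $e$ is evaluated, and it is required to be regular there. The condition is preserved by multiplication by $z$.

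**Proposition 4.** *There is an isometry $R\in\mathrm{End}(V)[[z,x,s]]$ with $\mathbb S=RS$ and $F^M=R\cdot F$. For each $v\in V$, the vector $\mathbb S^*v$ satisfies (12).*

*Proof.* Put $\tilde B_e=S(w_e)B_eS^*(-w_e)$. Summing over chains of edges $e_1,\dots,e_k$, with $k\ge1$ and weights $w_i$, define
$$R(u)=1+\sum\frac{\tilde B_{e_1}\cdots\tilde B_{e_k}}{(w_2-w_1)\cdots(w_k-w_{k-1})(u-w_k)},$$
$$E(z,u)=\sum\frac{\tilde B_{e_1}\cdots\tilde B_{e_k}}{(w_1-z)(w_2-w_1)\cdots(w_k-w_{k-1})(u-w_k)}.$$
The $k+1$ factors in the last denominator sum to $u-z$. Cancelling them one at a time, and reversing edges in the left part of the chain, gives
$$1+(u-z)E(z,u)=R^*(-z)R(u). \tag{13}$$
Setting $u=z$ shows that $R$ is an isometry. Put $M=R^{-1}$.

A two-pointed genus-zero graph is a chain with tails. By (10), the sum of these graphs is $\mathbb S=RS$. In $\mathbb S^*(z)=S^*(z)R^*(z)$, the nonzero poles come from the first edge $e$ of a chain. Their principal part is $B_e\mathbb S^*(-w_e)/(z+w_e)$, which is (12).

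For a general graph, remove all tails and then collapse the genus-zero chains. This leaves a stable graph. At its vertices, an insertion $a/(w-\psi)$ becomes the argument
$$[S(z)a/(w-z)]_+=S(w)a/(w-z)$$
of $F$. By (10) and (13), the chains over an edge of the stable graph sum to
$$E(z,-z')=\frac{1-M(z)M^*(z')}{z+z'}.$$
The chains leading to a leg with insertion $a/(u-\psi)$ sum to
$$\Big(\frac1{u-z}+E(z,u)\Big)S(u)a=\frac{M(z)\mathbb S(u)a}{u-z}.$$
Expanding at $u=\infty$, a polynomial insertion $a(z)$ becomes $M[\mathbb Sa]_+$. Hence $F^M=R\cdot F$. ∎

## 4. A mirror theorem in both MSP degrees

Extend $A_d$ to all $d\in\mathbb Z$ by the rule
$$A_{k+d}(h,z)=A_k(h,z)A_d(h+kz,z). \tag{14}$$
For $d<0$, the function $A_d$ is divisible by $h^4$. Let $Z_+$ and $Z_1$ be the values at $h=H$ and $h=1$ of
$$\sum_{i,j\ge0}\frac{x^iy^jA_{i-j}(h,z)}{j!\,z^j\prod_{m=1}^i(1-h-mz)}.$$
Also put
$$Z_-=\sum_{i\ge0}\sum_K\frac{(-xy)^is^K\alpha_K(z)\,\phi_{\bar K-1}}{i!\,z^i\prod_{0<b\le i+K/5}(1+bz)},\qquad Z=Z_++Z_1+Z_-,\qquad J=e^{120x/z}Z .$$
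Here $K>0$ is prime to 5 and $b\equiv K/5\bmod1$.

**Proposition 5.** $\mathbf f(z)=-zJ(-z)$.

*Proof.* Expanding at infinity gives
$$J=\mathbf 1_++\mathbf 1_1+5s\phi_0/z+O(z^{-2}).$$
By partial fractions and the uniqueness in §3.2, it suffices to show that $Z$ satisfies (12) and that $-zZ(-z)$ lies on the cones. The factor $e^{120x/z}$ preserves both properties.

*The residue condition.* There are four families of nonzero poles.

(a) *$Z_+$ at $z=(1-H)/k$.* Only terms with $i\ge k$ have this pole. At the pole, (14) gives $A_{i-j}(H,z)=A_k(H,z)A_{i-k-j}(1,z)$. Also
$$(1-H)\prod_{m\le i,\ m\ne k}(1-H-mz)=k!\,z^k\,(i-k)!\,(-z)^{i-k}.$$
So the residue of $\eta(a,Z_+)$ is (5) applied to $Z_1(z)$, with $w=-z$.

(b) *$Z_1$ at $z=-1/k$.* Again only $i\ge k$ matters. With $H=1+kw$ regarded as a variable, we have
$$A_{i-j}(1,w)=H^{-4}A_k(H,-w)A_{i-k-j}(H,w),$$
$$i!\,(-w)^i=k!\,(-w)^k\prod_{m=1}^{i-k}(1-H-mw).$$
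The principal part of $-5Z_1$ is $\mathrm{Res}_{w=-1/k}\,(-5Z_1(w))\,dw/(z-w)$. Now $dw=dH/k$ and $\int_Q(\cdot)=\mathrm{Res}_{H=0}\,5(\cdot)\,dH/H^4$. So this principal part is (5) applied to $Z_+(w)/(z-w)$.

(c) *$Z_-$ at $z=-5/k$.* For $K\equiv k \bmod 5$, at this point
$$\alpha_K(z)=\alpha_k(z)A_{(k-K)/5}(1,z),$$
and the right side vanishes if $K<0$. Removing $1+kz/5$ from $\prod(1+bz)$ leaves $l!(-z)^l\,j!\,z^j$, where $j=i+(K-k)/5$. This gives (6) applied to $Z_1(z)$, with $w=z$.

(d) *$Z_1$ at $z=5/k$, with $5\nmid k$.* The pole occurs when $j-i=(k+K)/5$ with $K>0$. At this point
$$\mathrm{Res}\,(-5A_{i-j}(1,z))=-\frac{\alpha_k(-z)\alpha_K(z)}k,\qquad j!\,z^j=l!\,z^l\prod_{0<b\le i+K/5}(1+bz).$$
This gives (6) applied to $Z_-(z)$, with $w=-z$. When $5\mid k$, the numerator of $A_{i-j}$ cancels the apparent pole.

*The cone $\mathcal L_1$.* Put $\mathcal H=1+zx\partial_x-zy\partial_y$ and $p(h)=5\prod_{m=1}^4(5h+mz)$. Then
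$$-zx\partial_x\mathcal H^4Z_1=x\,p(\mathcal H)Z_1,\qquad zy\partial_y\,p(\mathcal H)Z_1=y\,\mathcal H^4Z_1 .$$
Write $z\log Z_1=\sum Y_{ij}x^iy^j$. These equations express $i(1+(i-j)z)^4Y_{ij}$ and $j\,p(1+(i-j)z)Y_{ij}$ as polynomials in $z$ and earlier coefficients. By induction every $Y_{ij}$ is regular at $z=0$, as required.

*The cones $\mathcal L_\pm$.* Put
$$\beta(\lambda,z)=\sum_{j\ge0}\frac{(xy)^j}{j!\,z^j\prod_{m=1}^j(\lambda-mz)},\qquad k_\pm(\vartheta)=e^{\ell_\pm(z\pm z\vartheta,\,z)}\,\beta(1-z\vartheta,\pm z).$$
By (8),
$$Z_+=\Delta_+(-z)\sum_dx^dA_d(H,z)\,k_+(H/z+d),\qquad Z_-=\Delta_-(-z)\sum_Ks^K\alpha_K\phi_{\bar K-1}\,k_-(-K/5). \tag{15}$$
Thus $\Delta_\pm(-z)^{-1}Z_\pm$ is obtained by applying $k_\pm(\theta)$ to $I^\pm$, with $xy$ held constant.

We claim that $z\log k_\pm(\theta)$ is a power series in $z\theta$ and $z$. This is clear for the first factor. For $\beta$, let $\partial$ be the logarithmic derivative in $xy$. Then $Y=z\partial\log\beta$ satisfies $\lambda Y-z\partial Y=xy+Y^2$. So its coefficients are regular at $(\lambda,z)=(1,0)$.

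An operator $\exp(\Phi(z\theta,z)/z)$, with $\Phi$ a power series, preserves families on a Givental cone. This is the argument of [CG, §8]: the vector $z^{-1}\Phi\,\mathbf f$ lies in $T$, so the flow is tangent to the cone. As usual, the $\sigma_k^\pm$ are first treated as formal variables. They can then be specialized, because the $\sigma_k^\pm$ term raises degree by $k$. The mirror theorems and (9) finish the proof. ∎

Define operators on $V_+\oplus V_1\oplus V_-$ by
$$D_x=zx\partial_x+(H-1,0,0),\qquad D_y=zy\partial_y+(0,0,1).$$

**Lemma 6.** *For each $\Lambda\in\mathbb C[D_x,D_y]$ there is $v_\Lambda\in V[x,s,z]$ with*
$$e^{120x/z}\Lambda Z=\mathbb S^*v_\Lambda .$$
*The nine vectors for $\Lambda=1,D_x,\dots,D_x^4,D_y,\dots,D_y^4$ form a basis over $\mathbb C[x,s^{\pm1},z]$.*

*Proof.* Call $\mathbf g$ *admissible* if it satisfies (12) and its expansion at 0 lies in $S^*V[[z,x,s]]$. The vectors $J$ and $\mathbb S^*v$ are admissible.

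The operators $D_x$ and $D_y$ preserve admissibility. At $z=0$, this follows from §3.1 and the divisor equation. For (12), the constant terms of $D_x$ at the start and end of $e$ differ by $w_ed_0(e)$, which cancels the derivative of $B_e$ at $z=-w_e$. The same holds for $D_y$ with $d_\infty(e)$. Hence $\mathbf g=e^{120x/z}\Lambda Z$ is admissible.

Put $v_\Lambda=[\mathbb S(-z)\mathbf g]_+$, expanded at infinity. It is polynomial, by (4) and the formula for $Z$. The difference $\mathbf g-\mathbb S^*v_\Lambda$ is admissible and vanishes at $z=\infty$. Its lowest $\mathfrak m$-adic coefficient has no poles, because $B_e\equiv0$ and $S\equiv1$ modulo $\mathfrak m$. So the difference is zero.

The $\phi_{m-1}$-component of $\mathbf g$ is divisible by $s^m$. Divide by these powers and set $x=s=0$. The matrix of the nine vectors $\mathbf g$ becomes block triangular. Its diagonal blocks are $((h-1)^i)_{0\le i\le4}$ and $(\alpha_m(1+mz/5)^{j-1})_{1\le m,j\le4}$, and both are invertible. So $\det(v_\Lambda)$ is nonzero and divisible by $s^{10}$.

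Now restore $t$. Give $x,y,z,t,h$ weight 1 and give $\phi_{m-1}$ weight $4m/5$. By (3) and the formula for $Z$, both $\mathbb S$ and $Z$ have weight 0. In the basis $h^i,\phi_j$, their expansions at infinity are polynomial in $t$. So $\det(v_\Lambda)$ is a polynomial of weight $20-18=2$. It is therefore a nonzero constant times $s^{10}$. ∎

## 5. The two critical points

Put
$$\omega=\sqrt{1-4xy},\qquad\omega_\pm=\mp\omega,\qquad q_\pm=\frac{1+\omega_\pm}{2y},\qquad\kappa=\omega^{-1/2}.$$
The $q_\pm$ are the roots of $yq+x/q=1$. We have $q_+=x(1+O(xy))$, and we take $q_-^{-1/5}=s(1+O(xy))$.

Inside $\mathbb K=\mathrm{Frac}\,\mathbb C[[x,s]]$, consider the ring
$$\mathbb A=\mathbb C\big[x^{\pm1},s^{\pm1},\omega^{\pm1},(1-5^5q_+)^{-1},(1-5^5q_-)^{-1}\big].$$
It has an involution $\iota$ that fixes $x,s$ and sends $\omega$ to $-\omega$. This involution exchanges $q_+$ and $q_-$.

Below, the factor $x^{-H/z}$ is omitted on the $-$ side.

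**Proposition 7.** *There are $u_\pm\in\mathfrak m$ and $\epsilon_\pm\in1+z\mathbb C[[z]]$ with the following property. For every $\Lambda\in\mathbb C[D_x,D_y]$,*
$$(\mathbb S^*v_\Lambda)_\pm=\kappa\,e^{u_\pm/z}\epsilon_\pm(z)\Delta_\pm(-z)\,x^{-H/z}\,\mathbf I^\pm(q_\pm)\,n_{\Lambda,\pm}, \tag{16}$$
*where $n_{\Lambda,\pm}\in\mathsf B\otimes\mathbb A((z))$ and $\iota(n_{\Lambda,+})=n_{\Lambda,-}$.*

*For $\Lambda=(D_x-D_y+1)^i$ with $0\le i\le3$, the vector $n_{\Lambda,\pm}$ is $D^i$ plus terms of higher degree.*

*Proof.* Put $K_+(\vartheta)=x^{\vartheta-1/z}k_+(\vartheta)$ and $K_-(\vartheta)=y^{1/z-\vartheta}k_-(\vartheta)$. By (8), both satisfy
$$z\partial_yK(\vartheta)=K(\vartheta+1),\qquad-z\partial_xK(\vartheta)=K(\vartheta-1). \tag{17}$$
The same equations hold for the formal stationary phase expansions of
$$\int e^{(yq-x/q)/z}\,q^{\vartheta-1/z}\,\frac{dq}q$$
at its critical points $q_\pm$. Substitute $q=q_\pm e^v$. Up to a constant factor, these expansions are
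$$\kappa\,e^{(\omega_\pm\pm1)/z}\,q_\pm^{\vartheta-1/z}\,P(\omega_\pm,\vartheta,z), \tag{18}$$
where one series serves for both points:
$$P(w,\vartheta,z)=e^{-\frac z{2w}\partial_v^2}\exp\Big(\vartheta v+\frac{w(\cosh v-1-v^2/2)+\sinh v-v}z\Big)\Big|_{v=0}.$$
This series lies in $1+z\,\mathbb Q[w^{-1},\vartheta][[z]]$.

Both $K_+$ and (18) for $+$ are $x^{\vartheta-1/z}$ times a power series in $xy$, with constant term $k_0\in1+z\mathbb C[\vartheta][[z]]$. The first equation in (17) determines such a series from $k_0$. The second gives $(1-z\vartheta)k_0(\vartheta)=k_0(\vartheta-1)$. A periodic polynomial is constant, so $k_0$ is unique up to a factor in $1+z\mathbb C[[z]]$. The argument for $-$ is the same with the two equations exchanged. Thus $K_\pm$ is $\epsilon_\pm(z)$ times (18).

In (15), the operators $D_x,D_y$ act on $K_\pm$ as $zx\partial_x,zy\partial_y$. By (17),
$$\Lambda K_\pm(\vartheta)=\sum_j\lambda_j(x,y,z)K_\pm(\vartheta+j),$$
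with the same polynomials $\lambda_j$ for both signs. Substitution into (15) gives (16), with
$$u_+=120x+1-\omega-\log(q_+/x),\qquad u_-=120x+\omega-1-\log(yq_-).$$
The vector $n_{\Lambda,\pm}$ is the operator $\sum_j\lambda_jq_\pm^jP(\omega_\pm,\theta+j,z)$, reduced by the Picard–Fuchs equation at $q=q_\pm$. This reduction writes each $\theta^k$ as an $\mathcal O$-linear combination of the $z^{-i}b_i$. The claims about $\mathbb A$ and $\iota$ follow.

Finally, $D_x-D_y+1$ acts on $K_\pm(\vartheta)$ by $z\vartheta$. For its $i$th power the operator is therefore $D^iP(\omega_\pm,\theta,z)$, which proves the last claim. ∎

## 6. Leading terms

Grade $V_\pm((z))$ and $\mathsf B((z))$ as in §1, with coefficients in $\mathbb K$ of degree 0. A map is *filtered* if it does not lower degree. Its *symbol* is its degree-preserving part. For example, $\Delta_\pm$ has symbol 1.

Split $F=F^++F^1+F^-+F^{\rm neck}$ according to the kind of vertex.

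**Lemma 8.**

1. *On $V_\pm$, the map $e^{-u_\pm/z}S^*$ is filtered, with symbol $x^{-H/z}S^{\pm*}(q_\pm)$.*
2. *$F^\pm_{g,n}$ vanishes in total degree greater than $n$. In total degree $n$, it equals $(\pm1)^{g-1}\kappa^{2-2g-n}\mathcal A^\pm_{g,n}(q_\pm)$.*
3. *$F^{\rm neck}_{1,n}$ vanishes in total degree at least $n$.*

*Proof.* Put $\mathbf f'_\pm=e^{u_\pm/z}\mathbf f_\pm$. Integrating the string equation shows that $\mathbf f'$ lies on the cones. It also shows that $S=e^{u_\pm/z}S'$, and that a stable correlator at $\mathbf f$ with insertions $a_i$ equals the correlator at $\mathbf f'$ with insertions $[e^{u_\pm/z}a_i]_+$. So $F^\pm$ is the same at $\mathbf f$ and at $\mathbf f'$. By Lemma 3, the part of $F^{\rm neck}$ with a given underlying cycle changes only by a scalar.

By Proposition 5 and (16) with $\Lambda=1$,
$$\mathbf f'_\pm=-z\kappa\,x^{H/z}I^\pm(q_\pm,-z)+\text{terms of degree at least }2 .$$
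Hence every term of the background $\mathbf t'$ has degree at least 1.

By dimension, a twisted $n$-point invariant vanishes in total degree greater than $n$, and equals the untwisted invariant in total degree $n$. Insertions of degree at least 1 preserve these statements, and only their degree-one parts contribute in the equality case.

So the leading terms are the untwisted correlators at the displayed point. The dilaton and divisor equations now give (1) and (2). On the $-$ side, the dilaton factor $(\kappa X^-/s)^{2-2g-n}$ combines with the vertex factor $(-1)^{g-1}s^{2-2g-n}$. Part (3) follows from Lemma 3 in the same way, since $S'$ is filtered. ∎

The same string flow at level 1 shows that $F^1_{g,n}$ vanishes on high powers of $z$. All graph sums below are therefore finite sums over $\mathbb K$.

## 7. Proofs of Theorems 1 and 2

Put $\lambda_\pm=\pm\kappa^2=\pm1/\omega$, so that $\iota(\lambda_+)=\lambda_-$. Let $\mathsf B_\pm$ be $\mathsf B$ with its pairing multiplied by $\lambda_\pm$.

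**Proposition 9.** *There is a factorization $R^*=C\,\Pi$ into isometries over $\mathbb K[[z]]$,*
$$V\xrightarrow{\ \Pi\ }\mathsf B_+\oplus\mathbb C\oplus\mathsf B_-\xrightarrow{\ C\ }V_+\oplus V_1\oplus V_-,$$
*where the pairing on $\mathbb C$ is an $\iota$-invariant unit of $\mathbb A$, such that:*

1. *$\Pi$ has entries in $\mathbb A[[z]]$, and $\iota$ exchanges $\Pi_+$ and $\Pi_-$ and fixes $\Pi_1$;*
2. *$C$ is block diagonal, and $C_\pm$ is filtered with symbol $\kappa G^\pm(q_\pm)$.*

*Proof.* Let $R^*_\pm:V\to V_\pm$ be the components of $R^*=(S^*)^{-1}\mathbb S^*$.

*Step 1: an algebraic factor.* By (16) and Lemma 8(1), we have $R_\pm^*v_\Lambda=\Gamma_\pm n_{\Lambda,\pm}$. Here $\Gamma_\pm$ is independent of $\Lambda$ and is filtered with symbol $\kappa G^\pm(q_\pm)$, so it is invertible over $\mathbb K((z))$. Using the basis in Lemma 6, we get
$$R^*_\pm=\Gamma_\pm N_\pm,$$
where $N_\pm$ has entries in $\mathbb A((z))$ and $\iota N_+=N_-$.

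*Step 2: removing poles in $z$.* Write $b_i=\sum_jb_{ij}(q,z)D^j$. Define
$$W_\pm b_i=\sum_jb_{ij}(q_\pm,z)\,v_{(D_x-D_y+1)^j}.$$
The maps $W_\pm$ have entries in $\mathbb A[z]$ and are exchanged by $\iota$. By Proposition 7, $N_\pm W_\pm$ is filtered with symbol 1. A geometric series inverts it over $\mathbb A((z))$.

Put $C_\pm=R_\pm^*W_\pm=\Gamma_\pm N_\pm W_\pm$. This map has no negative powers of $z$. Its symbol $\kappa G^\pm(q_\pm)$ is invertible over $\mathbb K[z]$, so $C_\pm$ is invertible over $\mathbb K[[z]]$. Therefore
$$\Pi_\pm:=C_\pm^{-1}R^*_\pm=(N_\pm W_\pm)^{-1}N_\pm$$
has entries in $\mathbb K[[z]]\cap\mathbb A((z))=\mathbb A[[z]]$, and $\iota\Pi_+=\Pi_-$.

*Step 3: making the factors isometric.* The leading part of $\eta$ on $V_\pm$ is $\pm(\ ,\ )_\pm$. By the choice of $\lambda_\pm$, the map $\gamma_\pm=C^*_\pm(-z)C_\pm(z)$ has symbol 1. Since $R$ is an isometry,
$$\gamma_\pm^{-1}=\Pi_\pm(z)\Pi^*_\pm(-z).$$
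So the $\gamma_\pm$ are defined over $\mathbb A[[z]]$ and are exchanged by $\iota$. The same holds for their binomial square roots.

Replace $C_\pm$ by $C_\pm\gamma_\pm^{-1/2}$ and $\Pi_\pm$ by $\gamma_\pm^{1/2}\Pi_\pm$. Now $C_\pm$ is an isometry with the same symbol. The $8\times9$ matrix $\Pi'=(\Pi_+,\Pi_-)$ satisfies $\Pi'(z)\Pi'^*(-z)=1$.

*Step 4: the ninth row.* Choose a constant orthonormal basis of $V$, and let $c(z)$ be the vector of signed maximal minors of $\Pi'$. Then $\Pi'c=0$. Also $\iota c=c$, because exchanging two blocks of four rows is an even permutation. By the Cauchy–Binet formula, $\eta(c(-z),c(z))$ is a nonzero constant times $\omega^8$.

Give $\mathbb C$ the inverse of this quantity as its pairing, and put $\Pi_1=\eta(c(-z),\cdot)$. Then $\Pi$ is an isometry. The isometry $C=R^*\Pi^{-1}$ has outer block rows $(C_+,0,0)$ and $(0,0,C_-)$, so it is block diagonal. ∎

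*Proof of Theorem 1.* First let $n\ge1$. We may assume that the $a_i$ are homogeneous. Write $f^\pm$ for the two series in the theorem.

Suppose first that the total degree of the $a_i$ is $n$. Propositions 4 and 9 give
$$C^*\cdot F=(\Pi^*)^{-1}\cdot F^M. \tag{19}$$
Evaluate (19) with all $a_i$ placed in $\mathsf B_+[z]$, and then with all placed in $\mathsf B_-[z]$. The forms $F^M$ take values in $\mathbb C[x,s^{\pm1}]$. So on the right we obtain two elements of $\mathbb A$ that are exchanged by $\iota$.

On the left, no level-1 vertex occurs, since $C$ is block diagonal and the graphs are connected. The legs have total degree at least $n$, and each edge has degree at least 2. By Lemma 8, a vertex vanishes if its inputs have degree greater than its valence. So a nonzero term has equality at every leg, edge and vertex. By Lemma 8(3), this excludes necklaces.

Only leading terms remain. The legs supply $\kappa^n$ and the vertices supply $\kappa^{2-2g-n}$. The signs from the vertices and edges multiply to $(\pm1)^{g-1}$. The left side is therefore
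$$\lambda_\pm^{1-g}f^\pm(q_\pm).$$
Since $\iota(\lambda_+)=\lambda_-$, we conclude that
$$f^+(q_+)\in\mathbb A,\qquad\iota\big(f^+(q_+)\big)=f^-(q_-). \tag{20}$$

Use $(q_+,s)$ as coordinates on $\mathbb C[[x,s]]$. Then
$$x=q_+(1-yq_+),\qquad\omega=1-2yq_+,\qquad q_-=y^{-1}-q_+ .$$
So $\mathbb A$ is a localization of $\mathbb C[q_+,s]$. The only inverted irreducible polynomials independent of $s$ are $q_+$ and $1-5^5q_+$. Since $f^+(q_+)$ is independent of $s$, it equals $f(q_+)$ for some $f\in\mathcal O$. Then (20) gives $f^-(q_-)=f(q_-)$. This proves the theorem in total degree $n$.

In any other total degree both series vanish, because $G^\pm$ preserves degree and the edges have degree 2.

For $n=0$, use the dilaton equation
$$\mathcal A^\pm_{g,n+1}(zX^\pm\mathbf 1_\pm,\dots)=(2g-2+n)\mathcal A^\pm_{g,n}(\dots).$$
This insertion vanishes on a vertex of type $(0,3)$. Since $G^\pm b_0=X^\pm\mathbf 1_\pm$, the one-point graph sum with input $zb_0$ is $2g-2$ times the zero-point graph sum. ∎

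*Proof of Theorem 2.* By Theorem 1, there are forms $\mathsf F$ with values in $\mathcal O$ such that
$$\mathcal A^\pm=G^\pm(-z)\cdot\mathsf F .$$
In the graded bases, $\mathbf I^\pm=S^{\pm*}G^\pm$ is a factorization into a unipotent lower triangular matrix and an upper triangular matrix. So the entries of both factors are rational functions of the entries of $\mathbf I^\pm$. This gives convergence and meromorphic continuation. Finally, $G^\pm(-z)=S^\pm(z)\mathbf I^\pm(-z)$, so
$$G^+(-z)G^-(-z)^{-1}=S^+\,\mathbb U\,(S^-)^{-1}. \qquad ∎$$

## 8. Cycle classes and the broad sector

The full FJRW state space is the sum of $V_-$ and an odd broad sector of dimension 204 and degree $3/2$. Let $\Omega^-$ be any cohomological field theory with unit on this space that satisfies the dimension axiom and extends the narrow FJRW classes. The constructions of [FJR] and [KL] are of this kind, once normalized as in §1.2. Let $\Omega^+$ be the GW theory on $H^*(Q)$.

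Shift $\Omega^\pm$ by $\tau^\pm$ and multiply $\Omega^\pm_{g,n}$ by $(X^\pm)^{2-2g-n}$. Extend $R_{\mathbb U}$ by any constant isometry from the broad sector to $H^3(Q)$.

**Corollary 10.** *After continuation, $\Omega^+=R_{\mathbb U}\cdot\Omega^-$ in $H^*(\overline M_{g,n})$, for all stable $(g,n)$ and all insertions.*

*Proof.* The map $R_{\mathbb U}$ preserves degree and sends the unit $X^-\mathbf 1_-$ to the unit $X^+\mathbf 1_+$. So both sides are cohomological field theories with the same pairing and unit [PPZ]. On both sides, the class with insertions $v_i$ has complex dimension $n-\sum\deg v_i$.

If no insertion is the unit, the class vanishes unless all insertions have degree 1. In that case it has dimension zero and is determined by its integral.

Unit insertions can be removed by pullback, except in types $(0,3)$ and $(1,1)$. In type $(0,3)$ the class is given by the pairing. In type $(1,1)$ it is determined by its integral against $\psi$.

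All the required integrals have even insertions, and the edge bivector has no odd component. They therefore agree by Theorem 2. ∎
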